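\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title{The cobordism category of topological $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Sd}{Sd}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\E}{\mathcal E}
\newcommand{\cob}{\mathsf{Cob}}
\newcommand{\Mfd}{\mathrm{Mfd}}
\newcommand{\Disk}{\mathrm{Disk}}
\newcommand{\Top}{\mathrm{Top}}

\begin{document}

\begin{abstract}
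We determine the homotopy type of the cobordism category of topological manifolds in dimension four, the case left open by a theorem of Gomez-Lopez and Kupers. For every tangential structure $\theta$, its classifying space is the infinite loop space $\Omega^{\infty-1}MT\theta$. The proof works uniformly in all dimensions. It identifies the classifying space and its deloopings with colimits, over all manifolds and open embeddings, of spaces of compactly supported maps to spheres.
\end{abstract}

\maketitle

\section{Introduction}

Galatius, Madsen, Tillmann and Weiss \cite{GMTW} proved that the classifying space of the cobordism category of smooth $d$-manifolds is the infinite loop space of a Thom spectrum. Gomez-Lopez and Kupers \cite{GLK} proved the topological counterpart: for a tangential structure $\theta\colon B\to B\Top(d)$ there is a weak equivalence
\[
\mathsf B\cob^\theta_d\simeq\Omega^{\infty-1}MT\theta,
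\]
provided that $d\neq4$. Here $MT\theta$ is the Thom spectrum of the inverse of the $\R^d$-bundle classified by $\theta$. Their argument reduces the statement to the smooth one by means of smoothing theory, and this is the source of the restriction. In dimension four the required form of smoothing theory is false, by the work of Freedman and Donaldson. As far as we know, the homotopy type of the four-dimensional category has remained undetermined.

We show that the equivalence holds for $d=4$ as well, for every $\theta$ (Theorem \ref{main}). The proof treats all dimensions at once and relies neither on \cite{GMTW} nor on \cite{GLK}. Its only specifically four-dimensional input is Quinn's theorem that an individual $4$-manifold without compact components is smoothable, and hence has a handle decomposition.

The method comes from the cobordism model for Waldhausen $K$-theory of Raptis and Steimle \cite{RS}. They use edgewise subdivision to compare a category of cospans with a construction in which the boundary of a cobordism has been discarded. The comparison succeeds because \emph{relative isomorphisms}, that is, maps which leave the relative part of a cobordism unchanged, give rise to homotopies. Manifolds do not form a Waldhausen category, so we adapt this idea and do not apply their theorem. We allow non-compact cobordisms carrying a compactly supported map to a sphere $S^k$. Open embeddings, along which such maps are extended trivially, play the role of relative isomorphisms. For $k=0$ this gives back $\cob_d^\theta$. After subdivision we can discard the boundaries, and the classifying space of the $k$-th category becomes
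\[
\Psi^{k+1}=\colim_M\,\Map_c(M,S^{k+1}),
\]
a homotopy colimit over all $d$-dimensional $\theta$-manifolds and open embeddings (Theorem \ref{comparison}). For $k\geq1$, relative isomorphisms turn every handle into a cylinder, which implies that $\Psi^k\simeq\Omega\Psi^{k+1}$. For $k>d$, the colimit can be computed from Euclidean spaces alone.

The last step is an application of nonabelian Poincar\'e duality, which is due to Salvatore \cite{Sa} and, for topological manifolds, to Lurie \cite{Lu}. Other ingredients also have precedents. Delooping one coordinate at a time until the problem becomes local is the strategy of Galatius and Randal-Williams \cite{GRW} in the smooth case. Families and their germs are used much as in \cite{GMTW}. The fibration argument in Proposition \ref{segal} is close in spirit to Steimle's additivity theorem \cite{St}.

\medskip

Section 2 introduces the cobordism categories with maps to spheres and establishes their formal properties by means of relative isomorphisms. Section 3 contains the comparison with the spaces $\Psi^k$ and the resulting deloopings. In Section 4 we identify these spaces, deduce the main theorem, and record some consequences in dimension four.

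\section{Cobordism categories with compact supports}

\subsection{Recollections}
Limits, colimits and fibres of spaces are meant in the homotopical sense. We write $|-|$ for classifying spaces and geometric realizations.

Families are recorded by presheaves on the category of Euclidean spaces $P=\R^m$ and smooth maps. The \emph{homotopy type} of a presheaf of sets or spaces is the realization of its values on the extended simplices. This construction preserves homotopy colimits and finite products, and it sends homotopies parametrized by $\R$ to homotopies. It recovers the weak homotopy type of a topological space from the presheaf of continuous maps into it. A map of presheaves is an \emph{equivalence} if it is one on homotopy types. The \emph{stalks} of a presheaf are the colimits of its values on the balls around $0\in\R^m$, for $m\geq0$. A map which is a weak equivalence on all stalks is an equivalence; see \cite[Part I and Appendix A]{ADH}.

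Let $\mathcal A$ be a category enriched in presheaves, and let $G$ and $F$ be a contravariant and a covariant enriched functor on $\mathcal A$. We denote their two-sided bar construction by $G\otimes_{\mathcal A}F$. It commutes with taking stalks and homotopy types, and we use the same notation for $\infty$-categories. Its homotopy type is the classifying space of the $\infty$-category of triples $(a,y\in G(a),x\in F(a))$. The space of maps from $(a,y,x)$ to $(a',y',x')$ is the fibre over $(y,x')$ of
\begin{equation}\label{maps}
\mathcal A(a,a')\longrightarrow G(a)\times F(a'),\qquad u\mapsto(u^*y',u_*x).
\end{equation}

Let $A$ be a manifold, possibly with boundary, and let $S^k=\R^k\cup\{\infty\}$ be based at $\infty$. The presheaf $\Map_c(A,S^k)$ consists of the continuous maps $P\times A\to S^k$ whose support is proper over $P$. Its homotopy type is the usual space of compactly supported maps. The presheaf $\Gamma^k(A)$ consists of the pairs $(\mathcal Z,f)$, where $\mathcal Z\subset P\times A$ is proper over $P$ and $f$ is the germ along $\mathcal Z$ of a continuous $\R^k$-valued function with zero set $\mathcal Z$. Both presheaves can be pushed forward along families of open embeddings and restricted to closed submanifolds.

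\begin{lem}\label{germs}
Taking the germ along the zero set is an equivalence $\Map_c(A,S^k)\to\Gamma^k(A)$.
\end{lem}

\begin{proof}
For $k=0$ it is an isomorphism. In general it is surjective on stalks, since a representative of $f$ may be divided by a cut-off function. So its \v Cech nerve has realization equivalent to $\Gamma^k(A)$. Two maps with the same germ along their common zero set are joined by a canonical homotopy through such maps: away from the zero set, identify $S^k\setminus\{0\}$ with $\R^k$ by inversion and interpolate linearly. Hence each term of the \v Cech nerve deforms onto the diagonal, and the \v Cech nerve is constant up to equivalence.
\end{proof}

Fix $d\geq1$. Manifolds are topological, Hausdorff and second countable. Besides the existence of collars \cite{Br}, we use two theorems about them.

\begin{itemize}
\item[(I)] \emph{Isotopy extension} (\cite[Theorem 5.1]{EK}, \cite[\S6]{Si}). Let $C$ be a compact subset of a manifold $V$ without boundary. Let $u_s$, for $s$ near $0\in\R^m$, be a continuous family of open embeddings of a neighbourhood of $C$ into $V$, with $u_0$ the inclusion. Then for $s$ near $0$ there is a continuous family of homeomorphisms $h_s$ of $V$, supported in a fixed compact set, such that $h_0=\id$ and $h_s=u_s$ on a fixed neighbourhood of $C$.
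\item[(H)] \emph{Handles} (\cite[Essay III, 2.1]{KS}, \cite{Qu}, \cite[8.2 and 9.2]{FQ}). Let $W$ be a $d$-manifold and $N$ a union of components of $\partial W$. If $d=4$, assume that $W$ has no compact component. Then $W$ has a locally finite handle decomposition on a collar of $N$. In particular, each compact subset has a neighbourhood obtained from $N\times[0,1]$ by attaching finitely many handles.
\end{itemize}

A \emph{domain} in a $d$-manifold $V$ without boundary is a closed subset $Q$ such that $(V,Q)$ is locally homeomorphic to $\R^d$ with a closed half-space. Every compact subset of $V$ lies in the interior of a compact domain. Indeed, take the compact components which it meets, apply (H) with $N=\varnothing$ to the non-compact components, and remove a thin open collar from the resulting handlebody.

\subsection{Definition of the cobordism categories}
Let $\Mfd$ be the category of $d$-manifolds without boundary, enriched by the presheaves $\Emb(M,M')$ of continuous families of open embeddings. Fix a map $\theta\colon B\to B\Top(d)$. The space $\Theta(M)$ of \emph{$\theta$-structures} on $M$ is the space of lifts along $\theta$ of the tangent classifier $M\to B\Top(d)$. It is a contravariant functor on the $\infty$-category $\Mfd$, and we write $\Mfd^\theta\to\Mfd$ for the corresponding right fibration \cite[\S2]{AF}.

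An \emph{$n$-cobordism} $\sigma=(V;V_0,\dots,V_n)$ is a manifold $V\in\Mfd$ together with domains such that $V_{i-1}\subset\inte V_i$. Its \emph{walls}, \emph{pieces} and \emph{core} are
\[
N_i=\partial V_i,\qquad W_i=V_i\setminus\inte V_{i-1},\qquad W(\sigma)=V_n\setminus\inte V_0.
\]
Thus $W_i$ is a cobordism from $N_{i-1}$ to $N_i$, and the core of a $0$-cobordism is its wall. Nothing is required to be compact.

For $M\in\Mfd$, let $\Emb(\sigma,M)$ be the presheaf of germs, along $P\times W(\sigma)\subset P\times V$, of open embeddings into $P\times M$ over $P$. The $n$-cobordisms form an enriched category $\W_n$, in which $\W_n(\sigma,\sigma')\subset\Emb(\sigma,V')$ consists of the germs which pull back $V_i'$ to $V_i$ for all $i$. Forgetting a domain and restricting germs makes $\W_\bullet$ a semi-simplicial enriched category. We put
\[
\Theta(\sigma)=\Theta\otimes_{\Mfd}\Emb(\sigma,-).
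\]
The presheaf $\Emb(\sigma,M)$ has the same stalks as $\colim_U\Emb(U,M)$, where $U$ runs through the open neighbourhoods of the core. Therefore $\Theta(\sigma)\simeq\colim_U\Theta(U)$. Collar neighbourhoods are cofinal, so this is the space of lifts of the tangent classifier over $W(\sigma)$.

For manifolds with boundary $\partial W=\partial_-W\sqcup\partial_+W$, the notation $\Emb(W,W')$ and $\Emb(\partial W,\partial W')$ refers to open embeddings which respect this decomposition.

\begin{lem}\label{collar}
\begin{itemize}
\item[(a)] The restriction $\Emb(W,W')\to\Emb(\partial W,\partial W')$ is a Serre fibration.
\item[(b)] Attach cylinders to $W$ and $W'$ at the incoming, or at the outgoing, boundary. Extending embeddings by a product over the cylinder is a fibre homotopy equivalence over $\Emb(\partial W,\partial W')$.
\item[(c)] Restriction is an equivalence from $\W_n(\sigma,\sigma')$ to the space of open embeddings $W(\sigma)\to W(\sigma')$ which preserve the walls and the pieces.
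\end{itemize}
\end{lem}

\begin{proof}
For a union $N$ of boundary components of $W$, put $W[t]=W\cup_N(N\times[0,t])$. A collar provides a continuous family of homeomorphisms $h_t\colon W[t]\to W$, for $0\leq t\leq1$, which fix the rest of the boundary and satisfy $h_0=\id$ and $h_t(x,t)=x$. Choose $h'_t$ for $(W',N')$ in the same way. Given $e\colon W\to W'$ and a path $\gamma$ of open embeddings $N\to N'$ starting at $e|_N$, set
\begin{equation}\label{lift}
e_t=h'_t\circ(e\cup\tilde\gamma)\circ h_t^{-1},\qquad\tilde\gamma(x,r)=(\gamma_r(x),r).
\end{equation}
For $N=\partial W$ this is a path lifting function, which proves (a). For constant $\gamma$, it is a fibrewise homotopy from the identity to the map of (b) followed by conjugation with $h_1$ and $h'_1$. This proves (b).

To extend an embedding of cores to a morphism of $\W_n$ is to give germs of embeddings of $V_0$ and of $V\setminus\inte V_n$ along their boundaries, with prescribed boundary values. Formula \eqref{lift}, with $\gamma$ constant, makes sense for families of such germs. At $t=1$ the resulting germ depends only on the boundary values, and it is defined for arbitrary boundary values. We obtain a section of the map in (c) and a deformation onto this section.
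\end{proof}

In view of (c), we often describe an $n$-cobordism by its core alone.

\begin{defn}
The \emph{topological cobordism category} $\cob_d^\theta$ is the semi-simplicial space whose $n$-th term is the $\infty$-groupoid of pairs $(\sigma,\ell\in\Theta(\sigma))$ with compact core, and of morphisms which are bijective on cores. Its realization is denoted by $\mathsf B\cob_d^\theta$.
\end{defn}

By Lemma \ref{collar}(c), the $n$-th term is the disjoint union, over the homeomorphism types of strings of $n$ composable compact cobordisms, of the homotopy orbit spaces
\[
\Theta(\sigma)/\!\!/\mathrm{Homeo}(W(\sigma);N_\bullet,W_\bullet).
\]
This is the usual nerve. Models by submanifolds of $\R^\infty$, as in \cite{GLK}, are particular choices of these moduli spaces, and adjoining formal identities does not affect the realization.

\begin{defn}
For $k\geq0$, let $\E^k_n$ be the $\infty$-category of triples $(\sigma,\ell,\psi)$ with $\sigma\in\W_n$, $\ell\in\Theta(\sigma)$ and $\psi\in\Map_c(W(\sigma),S^k)$. Its morphisms are called \emph{relative isomorphisms}. We define a semi-simplicial space $Y^k$ by
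\[
Y^k_n=|\E^k_n|=\Theta\otimes_{\W_n}\Map_c(W(-),S^k).
\]
\end{defn}

The name is borrowed from \cite{RS}. If $\psi$ is extended along an open embedding $W\subset W'$, its support $K$ does not change, and $W'$ is the pushout of $W\leftarrow W\setminus K\to W'\setminus K$.

\begin{prop}\label{zero}
There is a degreewise equivalence $\cob_d^\theta\to Y^0$.
\end{prop}

\begin{proof}
A compactly supported map $W(\sigma)\to S^0$ is the same as a compact open subset $K$ of the core, and these form a discrete space. The objects with $K=W(\sigma)$ span a full subcategory of $\E^0_n$, compatibly with faces, and this is the $n$-th term of $\cob_d^\theta$. Its inclusion has a right adjoint, which replaces $V$ by $V\setminus(W(\sigma)\setminus K)$.
\end{proof}

\subsection{Relative isomorphisms}
A semi-simplicial space $Y$ is \emph{Segal} if the maps $Y_n\to Y_1\times_{Y_0}\dots\times_{Y_0}Y_1$ are equivalences. We then write $Y(x,y)$ for the fibre of $Y_1\to Y_0\times Y_0$ over $(x,y)$. A point of $Y(x,y)$ is \emph{invertible} if composition with it gives equivalences $Y(y,z)\to Y(x,z)$ and $Y(z,x)\to Y(z,y)$ for all $z$. Invertibility is preserved by composition, and it depends only on the path component in $Y_1$.

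We fix $k$ and drop it from the notation $\E^k_n$. Let $\E(x,y)$ be the fibre over $(x,y)$ of the boundary functor $\partial\colon\E_1\to\E_0\times\E_0$. An object $x=(N,\ell,\psi)$ of $\E_0$ has a \emph{cylinder} $I_x\in\E(x,x)$, namely $N\times[0,1]$ with $\ell$ and $\psi$ extended constantly.

\begin{prop}\label{segal}
The semi-simplicial space $Y^k$ is Segal, the maps $|\E(x,y)|\to Y^k(x,y)$ are equivalences, and the cylinders are invertible.
\end{prop}

\begin{proof}
Write $F=\Map_c(-,S^k)$. Because of the collar, $F(W)\to F(\partial W)$ is a fibration on singular complexes.

\emph{Step 1: $\partial$ is a cartesian fibration.} Let $(W,\ell,\psi)\in\E_1$. Up to equivalence, a morphism to its boundary consists of an open subset $N'\subset\partial W$ with the restricted $\theta$-structure, a map $\psi'\in F(N')$, and a path from the extension of $\psi'$ to $\psi|_{\partial W}$. After a homotopy of $\psi$, we may assume that this path is constant and that $\psi$ is a product on a collar. Then $\psi$ is supported in
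\[
W'=(W\setminus\partial W)\cup N'.
\]
We claim that the relative isomorphism $W'\to W$ is cartesian. By \eqref{maps}, it suffices to show that for every cobordism $T$ the squares
\[
\begin{array}{ccc}
\Emb(T,W')&\to&\Emb(T,W)\\
\downarrow&&\downarrow\\
\Emb(\partial T,N')&\to&\Emb(\partial T,\partial W)
\end{array}
\qquad
\begin{array}{ccc}
F(W')&\to&F(W)\\
\downarrow&&\downarrow\\
F(N')&\to&F(\partial W)
\end{array}
\]
are homotopy cartesian. The first is a strict pullback along a fibration, by Lemma \ref{collar}(a). For the second, extend a map on $W$ constantly over the cylinder in $W[t]$ and compose with $h_t^{-1}$. This homotopy preserves both vertical fibres over a point of $F(N')$, and at $t=1$ it takes the larger fibre into the smaller one. The claim follows.

\emph{Step 2: gluing.} The functor
\begin{equation}\label{glue}
\E_n\longrightarrow\E_1\times_{\E_0}\dots\times_{\E_0}\E_1
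\end{equation}
is an equivalence. Indeed, each of the three spaces in \eqref{maps} is the iterated homotopy pullback of the corresponding spaces for the pieces over those for the walls. For embeddings this follows from Lemma \ref{collar}(a) and (c). For $\Theta$ and $F$ it holds because the walls are collared. So \eqref{glue} is fully faithful. An object of the target is a string of cobordisms with equivalences between adjacent boundaries. A cartesian lift of an equivalence is an equivalence, so by Step 1 we may replace the cobordisms successively until these identifications are homeomorphisms. They can then be glued, which shows that \eqref{glue} is essentially surjective.

We obtain gluing functors $\cup\colon\E(x,y)\times\E(y,z)\to\E(x,z)$, associative up to equivalence. Gluing a cylinder induces equivalences on the spaces of embeddings with prescribed boundary values, by Lemma \ref{collar}(b), and likewise on the spaces of $\theta$-structures and of maps to $S^k$. It also preserves homeomorphism types relative to the boundary. Hence $I_x\cup-$ and $-\cup I_y$ are self-equivalences of $\E(x,y)$.

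\emph{Step 3: the transport functors of $\partial$ induce equivalences on classifying spaces.} By symmetry, it suffices to consider $u^*\colon\E(x,y)\to\E(x',y)$ for a relative isomorphism $u\colon x'\to x$ given by an open subset $N'\subset N$. Removing $(N\setminus N')\times\{0\}$ from $I_x$ gives an object $C\in\E(x',x)$, and removing $(N\setminus N')\times\{1\}$ gives $C'\in\E(x,x')$. The natural morphism $C\cup W\to I_x\cup W$ is cartesian by Step 1, so
\[
u^*\circ(I_x\cup-)\simeq C\cup-.
\]
There are relative isomorphisms
\[
I_{x'}\cup I_{x'}\longrightarrow C\cup C'\quad\text{in }\E(x',x'),\qquad
C'\cup C\longrightarrow I_x\cup I_x\quad\text{in }\E(x,x),
\]
given by inclusion. They induce natural transformations between gluing functors, and thus homotopies on classifying spaces. By Step 2, both composites of $C\cup-$ and $C'\cup-$ therefore induce equivalences. So $C\cup-$ does, and so does $u^*$.

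By Steps 1 and 3 and Quillen's Theorem B, the functor $|-|$ preserves every pullback of $\partial$. Applied to the fibres of $\partial$ and to \eqref{glue}, this gives the first two assertions. The third then follows from Step 2.
\end{proof}

\begin{prop}\label{groupoid}
If $k\geq1$, every point of $Y^k_1$ is invertible.
\end{prop}

\begin{proof}
Let $(W,\ell,\psi)\in\E_1$ and $N=\partial_-W$. Homotopies of $\psi$ and relative isomorphisms do not change the component in $Y_1^k$, even if they alter the boundary. We may therefore use them freely.

Suppose first that $W$ is obtained from $N\times[0,1]$ by attaching one handle $D^i\times D^{d-i}$. The cocore $D=\{0\}\times D^{d-i}$ has a disc as a neighbourhood and $S^k$ is connected. So a compactly supported homotopy makes $\psi$ equal to $\infty$ near $D$. Now $W\setminus D\to W$ is a relative isomorphism. The manifold $W\setminus D$ is also an open subset of
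\[
(N\times[0,1])\cup(S^{i-1}\times D^{d-i}\times[1,2])\;\cong\;N\times[0,1],
\]
with complement $S^{i-1}\times D^{d-i}\times\{2\}$ in the outgoing boundary. This second inclusion is a homotopy equivalence, so $\ell$ extends over it, and it too becomes a relative isomorphism. Any object of $\E_1$ with core $N\times[0,1]$ is equivalent to a cylinder, since $\ell$ and $\psi$ can be deformed to products. Hence $W$ is invertible.

In general, first discard the components of $W$ which miss the support of $\psi$. Make $\psi$ equal to $\infty$ near an interior point of each of the finitely many remaining components, and remove these points. Now (H) applies in every dimension. It gives a neighbourhood $H$ of the support, built from $N\times[0,1]$ with finitely many handles. Regard $H$ as a cobordism from $N$ to $\partial H\setminus N$, with the restricted $\ell$ and $\psi$. If $U$ is the interior of $H$ as a subset of $W$, the inclusions $W\leftarrow U\to H$ are relative isomorphisms. Finally, $H$ is a cylinder or a finite composite of cobordisms with one handle each, so it is invertible.
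\end{proof}

\section{Comparison with compactly supported maps}

\subsection{Subdivision}
For a semi-simplicial space $Y$, define a bi-semi-simplicial space by $(\Sd Y)_{p,q}=Y_{p+1+q}$, using the ordinal sum $[p]\ast[q]$. This is the two-variable form of the edgewise subdivision used in \cite{RS}. Restriction to $[p]$ gives a map $|\Sd Y|\to|Y|$. The following facts are standard (compare \cite{ERW}); we include the argument since $Y$ has no degeneracies.

\begin{lem}\label{formal}
Let $Y$ be Segal, and suppose that $Y(x,x)$ contains an invertible point for every $x\in Y_0$.
\begin{itemize}
\item[(a)] The map $|\Sd Y|\to|Y|$ is an equivalence.
\item[(b)] If all points of $Y_1$ are invertible, then $Y(x,x)\to\Omega_x|Y|$ is an equivalence.
\end{itemize}
\end{lem}

\begin{proof}
Let $(x/Y)_n$ be the fibre over $x$ of the first vertex map $Y_{n+1}\to Y_0$. Choose an invertible $u\in Y(x,x)$, and let $S_n$ be the fibre over $u$ of the first edge map $Y_{n+2}\to Y_1$. The face map $d_1\colon S_\bullet\to(x/Y)_\bullet$ is precomposition with $u$, so it is a degreewise equivalence. Its realization is null-homotopic, because the maps $S_n\to(x/Y)_{n+1}$ form a cone with apex $u$. Thus $|x/Y|$ is contractible.

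The fibre of $|Y_{p+1+\bullet}|\to Y_p$ over a point with last vertex $x$ is $|x/Y|$, by the Segal condition. This proves (a). In (b), all face squares of $d_0\colon(x/Y)_\bullet\to Y_\bullet$ are homotopy cartesian. By \cite[Theorem 2.12]{ERW}, the fibre of $|x/Y|\to|Y|$ over $x$ is then $Y(x,x)$.
\end{proof}

\subsection{The comparison map}
For $k\geq0$ we set
\[
\Psi^k=\Theta\otimes_{\Mfd}\Map_c(-,S^k)=\colim_{M\in\Mfd^\theta}\Map_c(M,S^k),
\]
based at the empty manifold. A simplex of $\Sd Y^k$ has a distinguished middle piece $W_{p+1}$. We will choose a height function which changes sign in this piece, and then keep only what lies near its zeros.

For $\sigma\in\W_{p+1+q}$, let $\Gamma_{p,q}(\sigma)$ be the presheaf of triples $(\mathcal Z,f,g)$ such that $(\mathcal Z,f)\in\Gamma^k(W(\sigma))$ and $g$ is the germ along $\mathcal Z$ of a continuous real function on $P\times W(\sigma)$ with
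\begin{equation}\label{signs}
g<0\ \text{ on }\mathcal Z\cap(P\times V_p),\qquad g>0\ \text{ on }\mathcal Z\setminus(P\times\inte V_{p+1}).
\end{equation}
These conditions are preserved by morphisms and by the faces in both variables. Forgetting $g$ is an equivalence $\Gamma_{p,q}(\sigma)\to\Gamma^k(W(\sigma))$, because a Urysohn function gives a section and \eqref{signs} is a convex condition. For $M\in\Mfd$ put
\[
T_{p,q}(M)=\Emb(-,M)\otimes_{\W_{p+1+q}}\Gamma_{p,q}.
\]
By Lemma \ref{germs} and the definition of $\Theta(\sigma)$, there is an equivalence of bi-semi-simplicial spaces $\Theta\otimes_{\Mfd}T_{\bullet,\bullet}\simeq\Sd Y^k$.

The common zero set of $f$ and $g$ is proper over $P$ and lies in the interior of the middle piece. So the germ of $(f,g)$ along this set can be pushed forward by any $e\in\Emb(\sigma,M)$. This defines an augmentation
\begin{equation}\label{aug}
|T_{\bullet,\bullet}(M)|\longrightarrow\Gamma^{k+1}(M),
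\end{equation}
natural in $M$. We apply $\Theta\otimes_{\Mfd}-$, and use Proposition \ref{segal} and Lemmas \ref{germs} and \ref{formal}(a), to obtain the comparison map
\[
\tau\colon|Y^k|\simeq|\Sd Y^k|\longrightarrow\Psi^{k+1}.
\]

\begin{thm}\label{comparison}
For every $k\geq0$, the map $\tau\colon|Y^k|\to\Psi^{k+1}$ is an equivalence.
\end{thm}

\begin{proof}
It suffices to show that \eqref{aug} is a weak equivalence on the stalk at $0\in\R^m$, for all $M$ and $m$. A subscript $s$ denotes the value of a family at the parameter $s\in\R^m$. By properness, an element of the stalk of $\Gamma^j(A)$ amounts to a compact set $Z\subset A$ and the germ along $\{0\}\times Z$ of an $\R^j$-valued function $f$ on $\R^m\times A$ such that $f_0$ has zero set $Z$.

\emph{Step 1: reduction to a discrete problem.} The stalk of $T_{p,q}(M)$ is the nerve of an ordinary category. Its objects are tuples $(\sigma,e,f,g)$ of germs of families. A morphism to $(\sigma',e',f',g')$ is a germ of a family $u\colon\sigma\to\sigma'$ with $e'u=e$ and $u_*(f,g)=(f',g')$. Since $e'$ is injective, this category is a preorder.

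Define the \emph{trace} of an object to consist of
\begin{itemize}
\item the compact set $Z=e_0(f_0^{-1}(0))\subset M$,
\item the germs along $\{0\}\times Z$ of the images in $\R^m\times M$ of the sets $\R^m\times V_i$,
\item the germ along $\{0\}\times Z$ of $(f,g)\circ e^{-1}$, defined on the image of the core.
\end{itemize}
Morphisms preserve traces. Conversely, suppose that two objects have the same trace. Then $f_0^{-1}(0)$ has an open neighbourhood $U\subset V$ such that, for all $s$ near $0$, the map $(e'_s)^{-1}e_s$ is defined on $U$ and respects the domains and the functions. By properness, the zeros of $f_s$ and $f'_s$ stay in $U$ and in its image for $s$ near $0$. Thus the restriction of the first object to $U$ maps to both objects.

So the objects with a given trace form a codirected preorder, which is contractible. The stalk of $T_{p,q}(M)$ is therefore equivalent to the set of traces of its objects, compatibly with the faces and with \eqref{aug}. We keep the letters $V_i$, $f$ and $g$ for the data of a trace.

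Fix an element $\varphi$ of the stalk of $\Gamma^{k+1}(M)$, with compact zero set $Z_\varphi\subset M$. Let $A_{\bullet,\bullet}$ be the bi-semi-simplicial set of traces lying over $\varphi$. We must show that $|A|$ is contractible. Let $K\subset A$ be a finite subcomplex, possibly empty. We will construct a vertex $v$ of $A$ and contract $|K|$ to $v$ inside $|A|$.

\emph{Step 2: two new walls.} Choose representatives of the germs in each $\rho\in K$, and denote its compact set and functions by $Z_\rho$, $f_\rho$ and $g_\rho$. Represent $\varphi$ by a map $(f,g)$ on a product of a ball with an open set $O\supset Z_\varphi$, such that $(f_0,g_0)$ has zero set $Z_\varphi$. We take this product so small that, for all $\rho\in K$, it lies in the interior of the middle piece of $\rho$ and $(f,g)=(f_\rho,g_\rho)$ on it. In particular $Z_\rho\cap O=f_0^{-1}(0)$.

Let $L\subset O$ be a compact neighbourhood of $Z_\varphi$. By compactness, there is an $\varepsilon>0$ such that $|g_0|>\varepsilon$ at the zeros of $f_0$ on the frontier of $L$, and $|g_\rho|>\varepsilon$ on $\{0\}\times(Z_\rho\setminus\inte L)$ for all $\rho\in K$. The set
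\[
C=\{x\in L: f_0(x)=0,\ |g_0(x)|\leq\varepsilon\}
\]
is compact and lies in $\inte L$. For every $\rho\in K$ it is exactly the part of $Z_\rho$ where $|g_\rho|\leq\varepsilon$. Choose compact domains $Q_\pm$ with
\[
C\cap\{g_0=\pm\varepsilon\}\subset\inte Q_\pm,\qquad Q_\pm\subset O\cap\{\pm g_0>0\}.
\]
For $\rho\in K$, define germs of subsets along $\{0\}\times Z_\rho$ by
\begin{align*}
V_-&=(\R^m\times Q_-)\cup\{g_\rho<-\varepsilon\},\\
V_+&=\text{the complement of }(\R^m\times\inte Q_+)\cup\{g_\rho>\varepsilon\}.
\end{align*}
Near a point of $Z_\rho$ with $g_\rho\leq-\varepsilon$, both sets are everything. Near a point with $g_\rho\geq\varepsilon$, both are empty. Near any other point of $Z_\rho$, they agree with $\R^m\times Q_-$ and $\R^m\times(M\setminus\inte Q_+)$.

The same formulas, with $g$ in place of $g_\rho$, define two nested domains in a small open neighbourhood of $C$ in $\inte L$. They are independent of $s$ near $0$, and the zero set of $f_0$ in their core is the compact set $C\setminus\inte(Q_-\cup Q_+)$. Together with $(f,g)$ and the inclusion into $M$, they define a vertex $v\in A_{0,0}$.

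\emph{Step 3: inserting the walls.} For $\rho\in K_{p,q}$, let $\rho^+$ have the same compact set and functions as $\rho$, and the germs of subsets
\[
V_0,\dots,V_p,\ V_-,\ V_+,\ V_{p+1},\dots,V_{p+1+q}.
\]
We have $g_\rho<-\varepsilon$ on the part of $Z_\rho$ in $V_p$, and $g_\rho>\varepsilon$ on the part outside $\inte V_{p+1}$. So the local description in Step 2 shows that each of these germs lies in the interior of the next. The sign conditions \eqref{signs} hold for $V_-$ and $V_+$ by the choice of $Q_\pm$.

We check that $\rho^+$ is the trace of an object. Let $(\sigma,e,f',g')$ have trace $\rho$. Apply (I) in the interior of the middle piece of $\sigma$, to the compact set $e_0^{-1}(C)$ and the family $e_s^{-1}e_0$. Extend the resulting homeomorphisms $h_s$ by the identity. They form a family of automorphisms of $\sigma$. Precomposing $e$, $f'$ and $g'$ with this family does not change the trace, and it arranges that $e_s=e_0$ near $e_0^{-1}(C)$. By the local description of $V_\pm$, their preimages under $e_s$ are now domains in a small neighbourhood $U$ of $e_0^{-1}(Z_\rho)$, independent of $s$ near $0$. Restricting $\sigma$ to $U$ and inserting these two domains gives an object with trace $\rho^+$. Hence $\rho^+\in A_{p+1,q+1}$.

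The same $\varepsilon$ and $Q_\pm$ were used for all of $K$, so $\rho\mapsto\rho^+$ commutes with the faces of $K$. Deleting the two new domains from $\rho^+$ gives $\rho$, and deleting all the old ones gives $v$. In barycentric coordinates $a\in\Delta^p$ and $b\in\Delta^q$, the formula
\[
(\rho;a,b)\longmapsto\bigl(\rho^+;((1-t)a,t),(t,(1-t)b)\bigr),\qquad0\leq t\leq1,
\]
therefore defines a homotopy from the inclusion $|K|\subset|A|$ to the constant map at $v$.
\end{proof}

\subsection{Deloopings}
The comparison theorem describes both the original cobordism category and its deloopings.

\begin{cor}\label{deloop}
There are pointed equivalences, natural in $\theta$,
\[
\mathsf B\cob_d^\theta\simeq\Psi^1,\qquad\Psi^k\simeq\Omega\Psi^{k+1}\quad(k\geq1).
\]
\end{cor}

\begin{proof}
The first follows from Proposition \ref{zero} and Theorem \ref{comparison}. For the second, note that $\E^k(\varnothing,\varnothing)$ is the $\infty$-category of triples $(M,\ell,\psi)$ in which $M$ has no boundary. Its classifying space is $\Psi^k$. Propositions \ref{segal} and \ref{groupoid}, Lemma \ref{formal}(b) and Theorem \ref{comparison} now give
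\[
\Psi^k\simeq Y^k(\varnothing,\varnothing)\simeq\Omega_\varnothing|Y^k|\simeq\Omega\Psi^{k+1}.
\]
All these maps are natural in $\theta$. They are pointed because the base points come from the initial structure $B=\varnothing$, for which all the spaces are contractible.
\end{proof}

\section{Application: The homotopy type in dimension four}

\subsection{The Thom spectrum}
Let $\Disk\subset\Mfd$ and $\Disk^\theta\subset\Mfd^\theta$ be the full subcategories of finite disjoint unions of copies of $\R^d$. We recall three results.

\begin{itemize}
\item[(1)] \emph{Nonabelian Poincar\'e duality} \cite[Theorem 5.5.6.6]{Lu}. Let $M$ be a topological $d$-manifold and $X$ a pointed $(d-1)$-connected space. Then the canonical map
\[
\colim_{U\in\Disk_{/M}}\Map_c(U,X)\longrightarrow\Map_c(M,X)
\]
is an equivalence. There is no restriction on $d$.
\item[(2)] $\Disk^\theta$ is the symmetric monoidal envelope of a unital $\infty$-operad $E_B$ whose underlying $\infty$-category is $B$. This operad is the colimit over $b\in B$ of the operads $E_{\{b\}}$, and each of these is equivalent to the little discs operad $E_d$. See \cite[\S\S2.3.4 and 5.4.2]{Lu} and \cite[\S2]{HKK}.
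\item[(3)] \emph{The recognition principle} (\cite{Ma}, \cite[\S5.2.6]{Lu}). The functor $\Omega^d$ is an equivalence from pointed $(d-1)$-connected spaces to grouplike $E_d$-algebras. The functor $\Omega^\infty$ is an equivalence from connective spectra to grouplike $E_\infty$-algebras.
\end{itemize}

For $b\in B$, let $U_b\cong\R^d$ be the corresponding Euclidean space, and let $S^{-\theta(b)}$ be the Spanier--Whitehead dual of its one-point compactification $U_b^+$. By definition, $MT\theta=\colim_{b\in B}S^{-\theta(b)}$.

\begin{prop}\label{thom}
For $k>d$ there is an equivalence $\Psi^k\simeq\Omega^\infty\Sigma^kMT\theta$, natural in $\theta$.
\end{prop}

\begin{proof}
Since $\Mfd^\theta\to\Mfd$ is a right fibration, $\Disk^\theta_{/(M,\ell)}\simeq\Disk_{/M}$. By (1), the functor $\Map_c(-,S^k)$ on $\Mfd^\theta$ is thus left Kan extended from $\Disk^\theta$, and
\[
\Psi^k\simeq\colim_{U\in\Disk^\theta}A(U),\qquad A(U)=\Map_*(U^+,S^k).
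\]
The functor $A$ takes disjoint unions to products, so it is an $E_B$-algebra in spaces. Its colimit over the envelope is the underlying space of the free $E_\infty$-algebra on this $E_B$-algebra \cite[\S3.1.3]{Lu}. The spaces $A(U)$ are connected, and $\Disk^\theta$ has an initial object. Hence this $E_\infty$-algebra is connected, and in particular grouplike.

Let $L(U)$ be the spectrum of pointed maps from $U^+$ to $\Sigma^\infty S^k$. This is an $E_B$-algebra in spectra under direct sum, and stabilization is a map of $E_B$-algebras $A\to\Omega^\infty L$. As the direct sum is the coproduct and $E_B$ is unital, $E_B$-algebras in spectra under direct sum are the same as functors from $B$ to spectra \cite[\S2.4.3]{Lu}. Under this identification $L$ is $b\mapsto\Sigma^kS^{-\theta(b)}$. For a connective spectrum $R$ we obtain a natural map
\begin{equation}\label{universal}
\Map(\Sigma^kMT\theta,R)\simeq\Map_{E_B}(L,R)\longrightarrow\Map_{E_B}(A,\Omega^\infty R).
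\end{equation}
By (2), this is the limit over $b\in B$ of the corresponding maps for $B=\{b\}$. In that case it is the map
\[
\Omega^d\colon\Map_*(S^k,\Omega^\infty\Sigma^dR)\longrightarrow\Map_{E_d}(\Omega^dS^k,\Omega^\infty R),
\]
which is an equivalence by (3). So \eqref{universal} is an equivalence.

The target of \eqref{universal} is $\Map_{E_\infty}(\Psi^k,\Omega^\infty R)$, and $\Sigma^kMT\theta$ is connective. Therefore $\Psi^k$ and $\Omega^\infty\Sigma^kMT\theta$ corepresent the same functor on grouplike $E_\infty$-algebras.
\end{proof}

\begin{thm}\label{main}
For every $d\geq1$, in particular for $d=4$, and every map $\theta\colon B\to B\Top(d)$, there is a weak homotopy equivalence, natural in $\theta$,
\[
\mathsf B\cob_d^\theta\simeq\Omega^{\infty-1}MT\theta.
\]
\end{thm}

\begin{proof}
Corollary \ref{deloop} and Proposition \ref{thom} give
\[
\mathsf B\cob_d^\theta\simeq\Psi^1\simeq\Omega^d\Psi^{d+1}\simeq\Omega^d\Omega^\infty\Sigma^{d+1}MT\theta\simeq\Omega^\infty\Sigma MT\theta.\qedhere
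\]
\end{proof}

\subsection{Topological and smooth $4$-manifolds}
Two consequences in the new dimension are immediate.

\begin{cor}
\begin{itemize}
\item[(a)] For the cobordism category of oriented topological $4$-manifolds and all $i\geq1$,
\[
\pi_i(\mathsf B\cob_4^{\mathrm{or}})\otimes\mathbb Q\cong H_{i+3}(B\mathrm{STop}(4);\mathbb Q).
\]
\item[(b)] If $\theta$ is a composite $B\to BO(4)\to B\Top(4)$, then $\mathsf B\cob_4^\theta$ is weakly equivalent to the classifying space of the cobordism category of smooth $4$-manifolds with structure $B\to BO(4)$.
\end{itemize}
\end{cor}

\begin{proof}
By Theorem \ref{main}, the group in (a) is $H_{i-1}(MT\theta;\mathbb Q)$ for $B=B\mathrm{STop}(4)$, and the Thom isomorphism applies. In (b), both spaces are equivalent to $\Omega^{\infty-1}MT\theta$, by Theorem \ref{main} and \cite{GMTW}.
\end{proof}

\begin{rem}
Part (b) cannot be proved by showing that the forgetful functor is an equivalence on morphism spaces. The connected sum of two copies of Freedman's $E_8$-manifold has trivial Kirby--Siebenmann invariant, so its tangent classifier lifts to $BO(4)$ \cite[\S8.7]{FQ}. It defines an endomorphism of the empty manifold in $\cob_4^\theta$ for $B=BO(4)$. By Donaldson's theorem \cite{Do}, it has no smooth structure.
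\end{rem}

\begin{thebibliography}{GMTW}

\bibitem[ADH]{ADH} A. Amabel, A. Debray and P. J. Haine, \emph{Differential cohomology: categories, characteristic classes, and connections}, arXiv:2109.12250.

\bibitem[AF]{AF} D. Ayala and J. Francis, \emph{Factorization homology of topological manifolds}, J. Topol. 8 (2015), 1045--1084.

\bibitem[Br]{Br} M. Brown, \emph{Locally flat imbeddings of topological manifolds}, Ann. of Math. 75 (1962), 331--341.

\bibitem[Do]{Do} S. K. Donaldson, \emph{An application of gauge theory to four-dimensional topology}, J. Differential Geom. 18 (1983), 279--315.

\bibitem[ERW]{ERW} J. Ebert and O. Randal-Williams, \emph{Semisimplicial spaces}, Algebr. Geom. Topol. 19 (2019), 2099--2150.

\bibitem[EK]{EK} R. D. Edwards and R. C. Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. 93 (1971), 63--88.

\bibitem[FQ]{FQ} M. H. Freedman and F. Quinn, \emph{Topology of $4$-manifolds}, Princeton University Press, 1990.

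\bibitem[GMTW]{GMTW} S. Galatius, I. Madsen, U. Tillmann and M. Weiss, \emph{The homotopy type of the cobordism category}, Acta Math. 202 (2009), 195--239.

\bibitem[GRW]{GRW} S. Galatius and O. Randal-Williams, \emph{Monoids of moduli spaces of manifolds}, Geom. Topol. 14 (2010), 1243--1302.

\bibitem[GLK]{GLK} M. Gomez-Lopez and A. Kupers, \emph{The homotopy type of the topological cobordism category}, Doc. Math. 27 (2022).

\bibitem[HKK]{HKK} G. Horel, M. Krannich and A. Kupers, \emph{Two remarks on spaces of maps between operads of little cubes}, arXiv preprint, 2022.

\bibitem[KS]{KS} R. C. Kirby and L. C. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies 88, 1977.

\bibitem[Lu]{Lu} J. Lurie, \emph{Higher Algebra}, version of September 2017.

\bibitem[Ma]{Ma} J. P. May, \emph{The geometry of iterated loop spaces}, Lecture Notes in Math. 271, Springer, 1972.

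\bibitem[Qu]{Qu} F. Quinn, \emph{Ends of maps. III: Dimensions $4$ and $5$}, J. Differential Geom. 17 (1982), 503--521.

\bibitem[RS]{RS} G. Raptis and W. Steimle, \emph{A cobordism model for Waldhausen $K$-theory}, J. London Math. Soc. 99 (2019), 516--534.

\bibitem[Sa]{Sa} P. Salvatore, \emph{Configuration spaces with summable labels}, Progr. Math. 196, Birkh\"auser, 2001, 375--395.

\bibitem[Si]{Si} L. C. Siebenmann, \emph{Deformation of homeomorphisms on stratified sets}, Comment. Math. Helv. 47 (1972), 123--163.

\bibitem[St]{St} W. Steimle, \emph{An additivity theorem for cobordism categories}, Algebr. Geom. Topol. 21 (2021), 601--646.

\end{thebibliography}

\end{document}
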